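# Optimal noise dependence in sparse population recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** In noisy population recovery, a distribution supported on $k$ unknown binary strings must be learned from samples whose bits are flipped independently with probability $(1-\mu)/2$. The best previous bounds, $k^{O(\log\log k+\log(1/\mu))}$ by Lovett and Zhang and $k^{\tilde O(1/\mu^4)}$ by De, Saks and Tang, are incomparable. Using polynomial interpolation and least squares on a discrete set, we show that for $\mu\le1/2$ the correct order is $k^{\Theta(\log(1/\mu))}$, in both samples and time. We also find the exact power of $\mu$: at fixed accuracy, the sample complexity is $\mu^{-2\lfloor\log_2k\rfloor-2}$, up to a fixed polynomial in $k$ and a logarithm of the dimension.

The main tool is a bound, sharp up to a polynomial in the number of nodes, on the smallest singular value of a Vandermonde matrix with arbitrary nodes in the hypercube.

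## 1 The Noisy Population Recovery problem

The Noisy Population Recovery problem [DRWY12, WiY12] asks:

> *A population consists of $k$ unknown types, each a string of $d$ bits. If individuals are drawn at random and each of their bits is reported with noise, how many reports are needed to find the types and their proportions?*

The question grew out of work on learning DNF formulas from restrictions. It is also a basic case of learning mixtures of product distributions, and it describes a survey in which every answer is protected by randomized response [War65]. The difficult regime is that of strong noise, where a report cannot be assigned to its type and the contributions of different types can almost cancel.

### 1.1 Main results

Let $\mu\in(0,1]$ be known. For $x\in\{0,1\}^d$, let $Q_x$ be the law of $x$ after each bit is flipped independently with probability $(1-\mu)/2$. For $f:\{0,1\}^d\to\mathbb R$, put $T_\mu f=\sum_xf(x)Q_x$. A function or distribution is *$k$-sparse* if its support has at most $k$ points.

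**Definition 1.** The sample complexity $n^*(k,d,\mu,\varepsilon)$ is the least $n$ for which some estimator $\hat P$, given $n$ independent samples from $T_\mu P$, satisfies $\mathbb P[\mathrm{TV}(\hat P,P)>\varepsilon]\le0.1$ for every $k$-sparse distribution $P$ on $\{0,1\}^d$.

Define
$$N=\mu^{-2\lfloor\log_2k\rfloor-2}+\varepsilon^{-2}\mu^{-2\lceil\log_2k\rceil}.$$
For $k\ge2$, $d\ge\lfloor\log_2k\rfloor+1$ and $\varepsilon\le1/6$, we prove
$$\frac Nk\ \lesssim\ n^*(k,d,\mu,\varepsilon)\ \lesssim\ \min\Big\{k^{16}N\log d,\ \ k^{16}N+\frac{k^2\log d}{\mu^4\varepsilon^2}\Big\}.\tag{1}$$
We also give an estimator that runs in time $(2/\mu)^{O(\log k)}(d/\varepsilon)^{O(1)}$. Neither result assumes that the strings are separated or that their probabilities are bounded below.

| Source | Bound | Applies to |
|---|---|---|
| [WiY12] | $k^{O(\log k+\log(1/\mu))}$ | samples and time |
| [LZ15] | $k^{O(\log\log k+\log(1/\mu))}$ | samples and time |
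| [DST16] | $k^{\tilde O(1/\mu^4)}$ | samples and time |
| $\ell_2$-approximation (Section 2.4) | $k^{O(\log(1/\mu))}$ | samples and time |
| Interpolation (Section 2.3) | $k^{O(1)}\mu^{-2\lfloor\log_2k\rfloor-2}$ | samples |
| Lower bound (Section 3) | $\Omega(\mu^{-2\lfloor\log_2k\rfloor-2})$ | samples |

*Table 1. Bounds for $\mu\le1/2$ and fixed $\varepsilon\le1/6$, with the dependence on $d$ omitted.*

Two consequences deserve emphasis.

**From polynomial to logarithmic exponent.** The degree of the polynomial in $k$ drops from $\tilde O(\mu^{-4})$ to $O(\log(1/\mu))$, which is optimal. For the sample complexity the degree is $2\log_2(1/\mu)+O(1)$. The power of $1/\varepsilon$, which grows with the noise in [DST16], is an absolute constant.

**Reverse Bonami–Beckner inequality.** For $k\ge2$ and $\mu\le1/2$, every $k$-sparse $f$ satisfies $\|T_\mu f\|_1\ge k^{-O(\log(1/\mu))}\|f\|_1$. This removes the $\log\log k$ from the inequality of [LZ15] and is optimal up to the constant in the exponent.

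We do not determine the best power of $k$ in (1) or the exact dependence on $d$. The fast estimator attains the optimal exponent of $1/\mu$ only up to a constant factor.

### 1.2 Related work

**Computer science literature.** Population recovery was introduced by Dvir, Rao, Wigderson and Yehudayoff [DRWY12]. When bits are erased rather than flipped, Moitra and Saks [MS13] gave a polynomial-time algorithm for every fixed erasure rate. For bit flips, Wigderson and Yehudayoff [WiY12] obtained a quasi-polynomial bound from partial identifiers of length $\log_2k$. Lovett and Zhang [LZ15] introduced a filter that suppresses strings far from a target, and we use their filter in Section 2.1. De, Saks and Tang [DST16] combined it with the robust local inverse of [MS13] to obtain the first polynomial bound for each fixed $\mu$.

**Statistics literature.** Without sparsity, the sample complexity under bit flips is exponential in $d^{1/3}$ [PSW17, DOS20]. With sparsity, moments of degree $\lfloor\log_2k\rfloor+1$ are known to identify the distribution, and similar facts hold for mixtures of subcubes [CM19] and of permutations [MW22]. For Mallows mixtures, Mao and Wu [MW22] found the high-noise exponent $2\lfloor\log_2k\rfloor+2$ with $k$ and the number of items held fixed. Our task is to attain this exponent with a prefactor polynomial in $k$.

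Our method has parallels in Wu and Yang's work on the distinct elements problem [WuY16]. They build a linear estimator from a polynomial that needs to be accurate only on the discrete set of values the parameter can take. They choose it by interpolation or least squares, and control its coefficients through the smallest singular value of a Vandermonde matrix. In our setting, the support of the population is the discrete set. The nodes are then multivariate, arbitrary and unknown, which calls for a new singular value bound and for a way to solve the least squares problem without seeing the nodes.

### 1.3 Organization

Section 2.1 turns interpolating polynomials into unbiased estimators, and Section 2.2 bounds their coefficients. Section 2.3 treats unknown supports, and Section 2.4 gives the fast estimator. Section 3 proves the lower bound, and Section 4 assembles the results. Appendix A covers erasures.

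### 1.4 Notations

We identify strings with subsets of $[d]=\{1,\dots,d\}$. Thus $|x|$ is the Hamming weight, $|x\oplus y|$ is the Hamming distance, and $x^A=\prod_{i\in A}x_i=\mathbf 1\{A\subseteq x\}$. The marginal of $f$ on $A\subseteq[d]$ is $f_A(z)=\sum_{x:\,x|_A=z}f(x)$. We write $A\sim u$ for a random set containing each coordinate independently with probability $u$.

For a multilinear polynomial $p(x)=\sum_Ac_Ax^A$, let
$$\|p\|_\theta^2=\sum_Ac_A^2\theta^{-|A|}.$$
We write $\mathbb P_x$ and $\mathbb E_x$ when the string behind a sample is $x$. Unmarked logarithms are natural, and the constants in $O(\cdot)$ and $\lesssim$ are absolute. Running times count arithmetic operations. Throughout, $\nu=\mu/2$.

We often use the fact that any $K$ strings remain distinct on some set of at most $K-1$ coordinates: keep adding a coordinate that splits a class of strings not yet distinguished.

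## 2 Estimators via discrete polynomial interpolation

Adding a fixed string to every sample translates the population by that string. It therefore suffices to explain how to estimate the probability of the zero string.

### 2.1 Performance guarantees for linear estimators

We first turn one sample into two at twice the noise. This is an instance of the extremal property of randomized response [KOV15].

**Lemma 1.** *From a sample of $Q_x$ one can generate, without knowing $x$, vectors $Z,Z'\in\mathbb R^d$ whose $2d$ entries are independent given $x$. Both $Z_i$ and $Z_i'$ have mean $x_i$, and they take values in a fixed subinterval of $[-1/\nu,1/\nu]$ of length $1/\nu$.*

*Proof.* Treat each coordinate separately and write bits as signs. Given the observed sign $y$, draw $(a,a')\in\{\pm1\}^2$ with probability
$$\tfrac14\big(1+\tfrac12y(a+a')+\nu^2aa'\big).$$
These four numbers are nonnegative and sum to one. If the true sign is $s=(-1)^{x_i}$, then $\mathbb Ey=2\nu s$. Hence $(a,a')$ has law $\frac14(1+\nu sa)(1+\nu sa')$. Put $Z_i=(1-a/\nu)/2$ and $Z_i'=(1-a'/\nu)/2$. ∎

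For multilinear $p$, the statistic $p(Z)$ is unbiased for $p(x)$, but its variance may grow exponentially with $|x|$. The second copy lets us offset this growth by the filter of [LZ15] without introducing bias.

**Proposition 1.** *Let $0\in S\subseteq\{0,1\}^d$ with $|S|\le K$, and let $\theta=\mu^2/16$. Suppose that $p$ is multilinear, $p(0)=1$, and $p$ vanishes on $S\setminus\{0\}$. Then there is a randomized statistic $g$ of one sample such that, for all $x\in S$,*
$$\mathbb E_xg=\mathbf 1\{x=0\},\qquad\mathbb E_xg^2\le8K\|p\|_\theta^2.$$

*Proof.* Put $t=\nu^2/2$, and call $x\in S$ far if $t|x|>\log(2K)$. Let $E$ be the event that $\sum_{i\in x}Z'_i\le|x|/2$ for every far $x$, and put $\pi(x)=\mathbb P_x[E]$. By Hoeffding's inequality, the condition belonging to a far $x$ fails under $\mathbb P_0$ with probability at most $e^{-t|x|}$. It holds under $\mathbb P_x$ with at most the same probability. Therefore
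$$\pi(0)\ge\tfrac12,\qquad\pi(x)\le2Ke^{-t|x|}\quad(x\in S),\tag{2}$$
the second bound being trivial when $x$ is not far.

Set $g=\mathbf 1_E\,p(Z)/\pi(0)$. By independence, $\mathbb E_xg=\pi(x)p(x)/\pi(0)=\mathbf 1\{x=0\}$ on $S$.

As a quadratic form in the coefficients of $p$, the quantity $\mathbb E_xp(Z)^2$ is the tensor product of the forms $(a,b)\mapsto\mathbb E_x(a+bZ_i)^2$. Since $\operatorname{Var}Z_i\le1/(4\nu^2)$ and $1/\theta=4/\nu^2$, the $i$th form is at most $a^2+b^2/\theta$ if $x_i=0$. If $x_i=1$, it is at most
$$(1+t)a^2+\Big(1+\frac1t+\frac1{4\nu^2}\Big)b^2\le(1+t)(a^2+b^2/\theta).$$
Tensor products preserve the order of positive semidefinite forms, so $\mathbb E_xp(Z)^2\le(1+t)^{|x|}\|p\|_\theta^2$. Multiplying by $\pi(x)/\pi(0)^2$ and using (2) finishes the proof. ∎

**Remark 1 (Choice of the discrete set).** The filter leaves strings of weight up to $M\asymp\mu^{-2}\log K$. One might look for a polynomial in $|x|$ that is small on $\{1,\dots,M\}$. By [WuY16, Lemma 1], the error at degree $L$ decays like $\exp(-\Theta(L^2/M))$, so the degree would have to grow polynomially in $1/\mu$. Interpolating only at the points of $S$ avoids this.

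### 2.2 Minimum singular values of Vandermonde matrices on the hypercube

We begin with the matrix
$$G_u=\big((1-u)^{|x\oplus y|}\big)_{x,y\in S},\qquad0\le u\le1,$$
where $G_1$ is the identity. The key observation is that halving $u$ shrinks its quadratic form by a factor of at most $|S|$.

**Lemma 2.** *Let $|S|\le K$, $D=\lfloor\log_2K\rfloor$ and $0<u\le1$. Then*
$$\lambda_{\min}(G_u)\ge\max\Big\{\frac{u^{\log_2K}}K,\ \frac{u^D}{8K^5}\Big\}.$$

*Proof.* Let $f$ be supported on $S$ with $\|f\|_2=1$, and put $\varphi(u)=f^\top G_uf$. Two strings $x,y$ agree on $A\sim u$ with probability $(1-u)^{|x\oplus y|}$, so
$$\varphi(u)=\mathbb E_{A\sim u}\|f_A\|_2^2.\tag{3}$$
In particular, $G_u$ is positive semidefinite.

Let $\hat f(B)=\sum_xf(x)(-1)^{|x\cap B|}$. If $B$ is a uniformly random subset of $A$, Parseval's identity for $f_A$ gives $\mathbb E\hat f(B)^2=\|f_A\|_2^2$. Averaging over $A\sim u$,
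$$\varphi(u)=\mathbb E_{B\sim u/2}\hat f(B)^2=\sum_B\hat f(B)^2(u/2)^{|B|}(1-u/2)^{d-|B|}.\tag{4}$$
Now $\hat f(B)$ is a signed sum of the values of $f_B$, at most $K$ of which are nonzero. As in the uncertainty principle of [DS89], Cauchy–Schwarz gives $\hat f(B)^2\le K\|f_B\|_2^2$. Comparing (4) with (3) at $u/2$, we obtain
$$\varphi(u)\le K\varphi(u/2).\tag{5}$$
Since $\varphi(1)=1$, it follows that $\lambda_{\min}(G_{2^{-j}})\ge K^{-j}$ for all integers $j\ge0$.

By the Schur product theorem, entrywise multiplication by a positive semidefinite matrix with unit diagonal cannot decrease the smallest eigenvalue. For $u\ge u'$, the matrix $G_u$ is such a product of $G_{u'}$ with some $G_{u''}$. Taking $u'=2^{-j}$ with $j=\lceil\log_2(1/u)\rceil$ proves the first bound.

For the second bound, the same fact lets us keep only a set of coordinates on which the points of $S$ are distinct. We may thus assume $d\le K$. Put $u_0=1/(K(K+1))$. If $u\ge u_0$, the first bound is at least $u^Du_0/K$, which suffices.

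Let $\varphi_0(u)$ be the part of the sum (4) with $|B|\le D$. When $u$ passes from $u_0$ to $u_0/2$, the term indexed by $B$ is multiplied by at most $2^{-|B|}/(1-Ku_0/2)$. Since $2^{D+1}\ge K+1$, inequality (5) gives
$$\frac{1-Ku_0/2}{K}\,\varphi(u_0)\le\varphi_0(u_0)+\frac{\varphi(u_0)}{K+1}.$$
This rearranges to $\varphi_0(u_0)\ge u_0\varphi(u_0)/2$. For $u\le u_0$, the first bound at $u_0$ now yields
$$\varphi(u)\ge\Big(\frac u{u_0}\Big)^D\varphi_0(u_0)\ge\Big(\frac u{u_0}\Big)^D\frac{u_0}2\cdot\frac{u_0^{D+1}}K=\frac{u^D}{2K^3(K+1)^2}\ge\frac{u^D}{8K^5}.\qquad∎$$

**Remark 2.** If $S$ is a subcube of dimension $D$, then $\lambda_{\min}(G_u)=u^D$, with the parity function as eigenvector. So the power of $u$ cannot be improved, and (5) can hold with equality.

Define the weighted Vandermonde matrix
$$V_\theta=\big(\theta^{|A|/2}x^A\big)_{x\in S,\ A\subseteq[d]},$$
and write $\sigma_{\min}^2(V_\theta)=\lambda_{\min}(V_\theta V_\theta^\top)$.

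**Lemma 3.** *For $|S|\le K$ and $0<\theta\le1$,*
$$\sigma_{\min}^2(V_\theta)\ge\max\Big\{\frac{\theta^{\log_2K}}{K^3},\ \frac{\theta^{\lfloor\log_2K\rfloor}}{8K^7}\Big\}.$$

*Proof.* The $(x,y)$ entry of $V_\theta V_\theta^\top$ is $(1+\theta)^{|x\cap y|}$. Since $2|x\cap y|=|x|+|y|-|x\oplus y|$, we have $V_\theta V_\theta^\top=WG_uW$. Here $W$ is diagonal with entries $(1+\theta)^{|x|/2}\ge1$, and $u=1-(1+\theta)^{-1/2}\ge\theta/4$. Apply Lemma 2 and $4^{\log_2K}=K^2$. ∎

**Theorem 1 (Known candidates).** *Let $|S|\le K$ and $s\in S$. There is a randomized statistic $g$ of one sample such that, for all $x\in S$,*
$$\mathbb E_xg=\mathbf 1\{x=s\},\qquad\mathbb E_xg^2\le\Gamma(K):=64K^{12}\mu^{-2\lfloor\log_2K\rfloor}.$$

*Proof.* Translate so that $s=0$, and take $\theta=\mu^2/16$. Let $a$ be the solution of $V_\theta a=(\mathbf 1\{x=0\})_{x\in S}$ of least Euclidean norm. The polynomial $p=\sum_Aa_A\theta^{|A|/2}x^A$ satisfies the hypotheses of Proposition 1, and
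$$\|p\|_\theta^2=\|a\|_2^2\le\sigma_{\min}^{-2}(V_\theta)\le8K^{11}\mu^{-2\lfloor\log_2K\rfloor}.\qquad∎$$

**Corollary 1.** *Every $k$-sparse $f$ satisfies*
$$\|T_\mu f\|_1\ge\frac{\mu^{2\lfloor\log_2k\rfloor}}{64k^{14}}\|f\|_1.$$

*Proof.* Let $S$ be the support of $f\neq0$, and let $s$ maximize $|f|$. Take $g$ from Theorem 1, and let $\bar g(y)$ be its conditional mean given the sample $y$. Then $f(s)=\sum_y\bar g(y)T_\mu f(y)$ and $|T_\mu f|\le|f(s)|\sum_{x\in S}Q_x$. By the Cauchy–Schwarz and Jensen inequalities,
$$f(s)^2\le\|T_\mu f\|_1\sum_y\bar g(y)^2|T_\mu f(y)|\le\|T_\mu f\|_1\,|f(s)|\,k\Gamma(k).$$
Finally, $|f(s)|\ge\|f\|_1/k$. ∎

### 2.3 Interpolation with an unknown support

**Theorem 2.** *For $k,d\ge2$ and $0<\varepsilon<1$, the upper bound in (1) holds.*

*Proof.* Consider all triples $(I,S,s)$ with $I\subseteq[d]$, $|I|\le2k$, $s\in S\subseteq\{0,1\}^I$ and $|S|\le2k$. There are at most $2k(d+1)^{2k}2^{4k^2}$ of them. Divide the samples into $b$ equal blocks. For each triple, apply the statistic of Theorem 1 to the coordinates in $I$, and let $\hat g(I,S,s)$ be the median of its block averages.

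Put $\delta(S)=1/(8k)$ if $|S|=2k$, and $\delta(S)=\varepsilon/(2k)$ otherwise. Call a $k$-sparse distribution $P'$ *feasible* if
$$|\hat g(I,S,s)-P'_I(s)|\le\delta(S)\quad\text{whenever }S\supseteq\operatorname{supp}P'_I.$$
The estimator returns any feasible distribution.

Take blocks of size
$$\big\lceil256k^2\big(\Gamma(2k)+\varepsilon^{-2}\Gamma(2k-1)\big)\big\rceil\lesssim k^{14}N,$$
where we used $\lfloor\log_2(2k-1)\rfloor=\lceil\log_2k\rceil$. If $S\supseteq\operatorname{supp}P_I$, Chebyshev's inequality puts each block average within $\delta(S)$ of $P_I(s)$ with probability at least $3/4$. The median then fails with probability at most $e^{-b/8}$. With $b=O(k^2+k\log d)$, the true $P$ is feasible with probability at least $0.95$.

Suppose $P$ and $\hat P$ are both feasible. Let $U$ be the union of their supports. Choose $I$ with $|I|\le2k$ on which the points of $U$ are distinct, and let $S=U|_I$. Feasibility gives $|P(x)-\hat P(x)|\le2\delta(S)$ on $U$, so $\mathrm{TV}(P,\hat P)\le|S|\delta(S)$. If $|S|=2k$, this bound is $1/4$, although the supports are disjoint, which is impossible. Hence $|S|<2k$ and $\mathrm{TV}(P,\hat P)\le\varepsilon$. The number of samples used is
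$$O\big(k^{15}(k+\log d)N\big),\tag{6}$$
which proves the first bound.

For the second bound we reduce the dimension. Let $\Delta_{ij}=P\{x:x_i\ne x_j\}$. A sample $Y$ satisfies $\mathbb E(-1)^{Y_i+Y_j}=\mu^2(1-2\Delta_{ij})$ for $i\ne j$. Put $\xi=\varepsilon/(4k)$. With probability at least $0.95$, $O(\mu^{-4}\xi^{-2}\log d)$ samples give estimates $\hat\Delta_{ij}$ that are all within $\xi$ of the truth.

Choose a maximal set $I_0$ of coordinates whose pairwise estimates exceed $\xi$. Its members are distinct as functions on $\operatorname{supp}P$, so $|I_0|\le2^k$. Each $i\notin I_0$ has a representative $j(i)\in I_0$ with $\hat\Delta_{i,j(i)}\le\xi$, and hence $\Delta_{i,j(i)}\le2\xi$. Every string with $P(x)>2\xi$ therefore satisfies $x_i=x_{j(i)}$ for all such $i$.

Extending $P_{I_0}$ by copying representatives thus gives a distribution within $2k\xi=\varepsilon/2$ of $P$. By (6), $O(k^{16}N)$ fresh samples estimate $P_{I_0}$ to within $\varepsilon/2$. ∎

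### 2.4 A fast estimator via $\ell_2$-approximation

The preceding estimator searches over supports. To avoid the search, we use the identity
$$P(0)=\min_{p:\,p(0)=1}\ \sum_xP(x)p(x)^2.\tag{7}$$
This is the least squares problem of [WuY16] with the unknown $P$ in place of the counting measure. Restricted to a space of polynomials, its value is the classical Christoffel function [Sze75].

The objective depends only on moments of $P$, which can be estimated. So a good interpolating polynomial only has to exist, and we need not know its nodes. We first show that one exists with low degree, and then find a short list of monomials that spans it.

**Lemma 4.** *Let $K\ge2$, $L=\lceil5\log_2K\rceil$ and $r\ge L$. Suppose $0\in S$, $|S|\le K$, and $|x|\le r$ for all $x\in S$. There is a polynomial $p=\sum c_Ax^A$ of degree at most $L$, equal to $\mathbf 1\{x=0\}$ on $S$, such that*
$$\|c\|_2^2\le2K^3(2er/L)^L.$$
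*Moreover, $c_A=0$ unless $A\subseteq x$ for some $x\in S$.*

*Proof.* Put $\beta=L/(2er)$ and $\theta=\beta^2$. The columns of $V_\theta$ with $|A|>L$ have squared Frobenius norm at most
$$K\sum_{j>L}(er\theta/L)^j\le K(\beta/2)^L\le K^{-4}\theta^{\log_2K}.$$
By Lemma 3, deleting them leaves a matrix with $\sigma_{\min}^2\ge\theta^{\log_2K}/(2K^3)$. Take the least-norm interpolant for this matrix, as in Theorem 1. It puts no weight on zero columns, and
$$\|c\|_2^2\le\|p\|_\theta^2\le2K^3\beta^{-2\log_2K}\le2K^3\beta^{-L}.\qquad∎$$

Fix a target accuracy $\xi\in(0,1)$, and set
$$K=k+1,\quad L=\lceil5\log_2K\rceil,\quad J=200L+\Big\lceil\frac{2\log(6/\xi)}{\log(1/\nu)}\Big\rceil,\quad\tau=\nu^J,\quad R=\frac{288J}{\nu^3}.$$
Note that $\tau\le K^{-5}$ and $6\sqrt\tau\le\xi$.

The procedure maintains an event $E$ determined by $Z'$, initially the sure event. Define
$$w(x)=P(x)\,\mathbb P_x[E],\qquad m_A=\sum_xw(x)x^A=\mathbb E[\mathbf 1_EZ^A].$$
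To *query* $A$ is to estimate $m_A$ by a sample average, clipped to $[0,1]$. We denote the answer by $\tilde m_A$. Queries have accuracy $\tau$ unless stated otherwise. For now we assume that every query meets its accuracy, and we count samples at the end.

Step 2 below is the level-by-level search for frequent sets of [AS94], with a rule that tightens the filter whenever the search would branch too much.

1. Query $\emptyset$. If $\tilde m_\emptyset<2\tau$, return $0$. Otherwise put $\mathcal F_0=\{\emptyset\}$.
2. For $j=0,\dots,J-1$, query once each set of the form $A\cup\{i\}$ with $A\in\mathcal F_j$ and $i\notin A$. For $A\in\mathcal F_j$, define $v^A\in\mathbb R^d$ by $v_i^A=\tilde m_{A\cup\{i\}}/\tilde m_A$ if $i\notin A$ and $\tilde m_{A\cup\{i\}}\ge2\tau$, and $v_i^A=0$ otherwise.
   - If some $v=v^A$ has $\|v\|_2^2>R$, replace $E$ by $E\cap\{\langle v,Z'\rangle\le\|v\|_2^2/12\}$ and restart from Step 1.
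   - Otherwise, let $\mathcal F_{j+1}$ consist of the sets $B$ of size $j+1$ that have $\tilde m_B\ge2\tau$ and all of whose $j$-element subsets lie in $\mathcal F_j$.
3. Let $\mathcal G=\mathcal F_0\cup\dots\cup\mathcal F_L$. Estimate the entries of $H=(m_{A\cup B})_{A,B\in\mathcal G}$ to accuracy $\tau/|\mathcal G|$, obtaining a symmetric matrix $\tilde H$. Return
$$\Lambda=\min\{c^\top(\tilde H+2\tau I)c:\ c_\emptyset=1\}.$$

**Lemma 5.** *The procedure restarts at most $k$ times. In each pass, $\sum_j|\mathcal F_j|\le(800/\nu^5)^J\le\nu^{-15J}$. The output is within $\xi$ of $P(0)$.*

*Proof.* **Restarts.** Suppose $v=v^A$ causes a restart. Every answer that is at least $2\tau$ satisfies $\tilde m/2\le m\le3\tilde m/2$. Hence
$$\sum_{x\supseteq A}w(x)\langle v,x\rangle=\sum_iv_im_{A\cup\{i\}}\ge\tfrac12\tilde m_A\|v\|_2^2.$$
Strings with $\langle v,x\rangle<\|v\|_2^2/6$ contribute at most $\frac14\tilde m_A\|v\|_2^2$ to this sum. The other strings therefore contribute at least $\frac\tau2\|v\|_2^2$.

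The nonzero entries of $v$ are at least $2\tau$, so $\langle v,x\rangle\le\|v\|_2^2/(2\tau)$ for every $x$. Those other strings thus have total $w$-mass at least $\tau^2$. One of them, say $x$, has $w(x)\ge\tau^2/k$.

By Hoeffding's inequality, this $x$ passes the new test with probability at most
$$e^{-\nu^2R/72}=e^{-4J/\nu}\le\tau^4,$$
and $0$ fails it with at most the same probability. From then on $w(x)\le\tau^4<\tau^2/k$, so different restarts select different support points. There are thus at most $k$ restarts. Since $k\tau^4\le\tau$, at all times
$$P(0)-\tau\le w(0)\le P(0).\tag{8}$$

**Size of the search.** Let $s_j=\sum_{A\in\mathcal F_j}\tilde m_A^2$. Whenever $\mathcal F_{j+1}$ is formed, each of its members extends $j+1$ members of $\mathcal F_j$. Hence
$$(j+1)s_{j+1}\le\sum_{A\in\mathcal F_j}\tilde m_A^2\|v^A\|_2^2\le Rs_j.$$
It follows that $s_j\le R^j/j!$, and so
$$\sum_j|\mathcal F_j|\le\tau^{-2}\sum_{j\le J}\frac{R^j}{j!}\le\tau^{-2}(eR/J)^J\le(800/\nu^5)^J.$$
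The last expression is at most $\nu^{-15J}$ because $\nu\le1/2$.

**Accuracy.** If Step 1 returns $0$, then (8) gives $P(0)\le4\tau\le\xi$. Otherwise the procedure reaches Step 3, where
$$H+\tau I\preceq\tilde H+2\tau I\preceq H+3\tau I.$$
For $p=\sum_{A\in\mathcal G}c_Ax^A$ we have $p(0)=c_\emptyset$ and $c^\top Hc=\sum_xw(x)p(x)^2$. Thus $\Lambda\ge w(0)\ge P(0)-\tau$.

For the upper bound, let $S=\{0\}\cup\{x:w(x)\ge3\tau\}$. By induction on $j\le J$, every $j$-element subset of a member of $S$ lies in $\mathcal F_j$. If $x\in S$ and $|x|\ge J$, this gives $(|x|/J)^J\le\binom{|x|}J\le|\mathcal F_J|$. So all members of $S$ have weight at most $r=800J/\nu^5$.

The polynomial $p$ supplied by Lemma 4 therefore uses only monomials from $\mathcal G$. It has at most $K(er/L)^L$ nonzero coefficients, so $p(x)^2\le K(er/L)^L\|c\|_2^2$ on the whole cube. The strings outside $S$ have total $w$-mass at most $3k\tau$. Using $kK+1\le K^2$ and $K^5\le2^L$, we get
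$$\Lambda-w(0)\le3\tau\big(kK(er/L)^L+1\big)\|c\|_2^2\le6\tau(2er/L)^{2L}\le6\nu^{J-10L}(4400J/L)^{2L}.$$
Since $J\ge200L$, we have $10L\le J/4$ and $(4400J/L)^{2L}\le2^{J/4}\le\nu^{-J/4}$. The right side is at most $6\sqrt\tau\le\xi$, and (8) completes the proof. ∎

**Theorem 3 ($\ell_2$-approximation).** *Let $k,d\ge2$ and $0<\varepsilon<1$. There is an estimator that learns every $k$-sparse $P$ to total variation error $\varepsilon$ with probability at least $0.9$, using*
$$(2/\mu)^{O(\log k)}\varepsilon^{-O(1)}\log d\ \text{ samples}\quad\text{and}\quad(2/\mu)^{O(\log k)}(d/\varepsilon)^{O(1)}\ \text{ time}.$$

*Proof.* First consider the cost of estimating one probability. Abort if there are more than $k$ restarts. Use a fresh batch of samples for each level of each pass, and one for Step 3. This makes at most $(k+1)(J+1)+1$ batches, and the queries of each batch are fixed before it is read.

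A batch serves at most $d\nu^{-O(J)}$ queries. Each averages a variable bounded by $\nu^{-J}$ and tolerates an error of at least $\nu^{16J}$. By Hoeffding's inequality, $\nu^{-O(J)}\log(d/\delta)$ samples in total make all answers accurate with probability $1-\delta$. Step 3 amounts to solving a positive definite linear system of size $\nu^{-O(J)}$. Also,
$$\nu^{-J}\le\nu^{-200L-1}(6/\xi)^2.$$

We now grow prefixes as in [DRWY12]. Take $\xi=\varepsilon/(2k)$ and start from the empty prefix. At length $j$, estimate the probabilities of both extensions of each retained prefix, applying the procedure to the $k$-sparse marginal $P_{[j]}$. Retain those whose estimates exceed $\xi$, and abort if there are more than $k$.

All calls may share the same samples. Indeed, take $\delta=1/(20kd)$ and apply a union bound to the fixed family of at most $2kd$ extensions of prefixes of positive probability. On the resulting event, induction shows that every retained prefix has positive probability, so only members of this family are examined. Every prefix of probability greater than $2\xi$ is retained.

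The estimates at length $d$ are then supported in $\operatorname{supp}P$ and have $\ell_1$ error at most $2k\xi=\varepsilon$. Normalizing at most doubles the $\ell_1$ error, so the total variation error is at most $\varepsilon$. ∎

## 3 Optimality of the noise dependence

The lower bound uses the standard example of even against odd parity, in two forms.

**Theorem 4.** *Let $k\ge2$, $d\ge\lfloor\log_2k\rfloor+1$ and $\varepsilon\le1/6$. Then*
$$n^*(k,d,\mu,\varepsilon)\gtrsim\mu^{-2\lfloor\log_2k\rfloor-2}+\frac{\mu^{-2\lceil\log_2k\rceil}}{k\varepsilon^2}.$$

*Proof.* Suppose $P_+$ and $P_-$ are $k$-sparse and $\mathrm{TV}(P_+,P_-)>2\varepsilon$. Put
$$h^2=\sum_y\Big(\sqrt{T_\mu P_+(y)}-\sqrt{T_\mu P_-(y)}\Big)^2.$$
A successful estimator forces the two laws of $n$ samples to be at total variation distance at least $0.8$. That distance is at most $\sqrt{nh^2}$, so $n\ge0.64/h^2$.

Our examples vary only in the first $j$ coordinates, and we ignore the rest. Let $U_+$ and $U_-$ be uniform on the even and the odd strings of $\{0,1\}^j$. Each has $2^{j-1}$ support points, and
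$$T_\mu U_\pm(y)=2^{-j}\big(1\pm\mu^j(-1)^{|y|}\big).\tag{9}$$

For the first term, take $j=\lfloor\log_2k\rfloor+1$ and $P_\pm=U_\pm$. Then $h^2=2-2\sqrt{1-\mu^{2j}}\le2\mu^{2j}$.

For the second term, take $j=\lceil\log_2k\rceil$ and $a=3\varepsilon\le1/2$. Since $2^{j-1}+1\le k$, the distributions $P_\pm=(1-a)\delta_0+aU_\pm$ are $k$-sparse. Their distance is $a$, and $T_\mu P_++T_\mu P_-\ge Q_0$. Therefore
$$h^2\le\sum_y\frac{(2a\,2^{-j}\mu^j)^2}{Q_0(y)}=\frac{4a^2\mu^{2j}}{(1-\mu^2)^j}.$$
If $\mu^2\le1/2$, this is at most $8ka^2\mu^{2j}$, as required.

If $\mu^2>1/2$, use instead a single bit with means $(1\pm a)/2$. Then $h^2\le2a^2$, and the claim follows from $\mu^{-2j}\le2k$. ∎

## 4 Proof of the results in Table 1

- The upper bound in (1) is Theorem 2, and the lower bound follows from Theorem 4. For fixed $\varepsilon$, $N$ has order $\mu^{-2\lfloor\log_2k\rfloor-2}$, so these two theorems give the last two rows of the table.
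- The running time is given by Theorem 3, since $(2/\mu)^{O(\log k)}=k^{O(\log(1/\mu))}$ for $\mu\le1/2$. By Theorem 4, every estimator needs $\Omega(k^{2\log_2(1/\mu)})$ samples, so this exponent has the optimal order.
- The reverse Bonami–Beckner inequality is Corollary 1. For its optimality, take $f=U_+-U_-$ with $j=\lfloor\log_2k\rfloor$. This function is $k$-sparse, and (9) gives $\|T_\mu f\|_1=\mu^j\|f\|_1$.

## Appendix A Connection with the erasure model

In lossy population recovery, a sample reveals $(A,x|_A)$ with $A\sim\mu$. Lemma 2 applies directly. Given $s\in S$ with $|S|\le K$, let $f$ be the function supported on $S$ that solves $G_\mu f=(\mathbf 1\{x=s\})_{x\in S}$, and put $g=f_A(x|_A)$. For $x\in S$ we have $\mathbb E_xg=(G_\mu f)(x)=\mathbf 1\{x=s\}$. By (3),
$$\mathbb E_xg^2\le f^\top G_\mu f=(G_\mu^{-1})_{ss}\le8K^5\mu^{-\lfloor\log_2K\rfloor}.$$

Using this statistic in the proof of (6) shows that $k^{O(1)}\mu^{-\lfloor\log_2k\rfloor-1}\log d$ samples suffice at fixed accuracy. Conversely, take $j=\lfloor\log_2k\rfloor+1\le d$. Samples from $U_+$ and $U_-$ have the same law unless all $j$ coordinates are revealed, so $\Omega(\mu^{-j})$ samples are necessary.

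Theorem 3 also holds for erasures, because filling the erased positions with fair bits produces a sample of $T_\mu P$.
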